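\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\def\cc{{\mathbb C}}
\def\rr{{\mathbb R}}
\def\zz{{\mathbb Z}}
\def\eps{\varepsilon}
\def\brho{{\boldsymbol\rho}}
\def\sA{{\mathsf A}}
\def\sK{{\mathsf K}}
\def\sN{{\mathsf N}}
\def\sS{{\mathsf S}}
\def\calv{{\mathcal V}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\begin{document}

\title[Polynomially integrable metrics on the torus]
{Complete description of metrics on the two-torus whose geodesic flows admit polynomial integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe all smooth Riemannian metrics on the 2-torus whose geodesic flow has a nontrivial integral polynomial in momenta. If the least degree of such an integral is $n\geq3$, then the metric and the integral are recovered from $n$ periodic plane curves by an explicit integral equation. We determine exactly which systems of curves occur.
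\end{abstract}
\maketitle

\section{Introduction}

\subsection{Definitions and results}\label{defs}
Let $g$ be a $C^\infty$ Riemannian metric on the 2-torus. By uniformisation, the torus is $T=\cc/\Gamma$ for a lattice $\Gamma$, and $g=\lambda(z)\,dz\,d\bar z$. A \emph{polynomial integral} of $g$ is a smooth function on $T^*T$ which is a homogeneous polynomial in the momenta and commutes with $H=\frac12|p|_g^2$. It is \emph{trivial} if it is a constant multiple of a power of $H$. If a nontrivial polynomial integral exists, we call the least degree of such an integral the \emph{degree of $g$}.

The metrics of degree $1$ and $2$ are known. We answer the following question:
\begin{itemize}
\item[\ ] {\it What are all the metrics of degree $n\geq3$ on the torus?}
\end{itemize}
No genericity, analyticity or smallness is assumed. To state the answer, put
\[
\eps=e^{i\pi/n},\qquad a=\tfrac1n-\tfrac12,\qquad
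\alpha_j(z)=\Im(\eps^jz),\quad j\in\zz/2n .
\]
The lattice $\Gamma$ is \emph{adapted} if each line $\alpha_j=0$ contains a nonzero vector of $\Gamma$. Examples are $\zz[i]$ for $n=4$ and $\zz[e^{i\pi/3}]$ for $n=3,6$.

\smallskip\noindent{\bf Stars.}
Let $\brho=(\rho_j)$ be positive numbers with $\rho_{j+n}=\rho_j$. Their \emph{star} is the union of the $2n$ segments $\eps^j[0,\rho_j^{1/n}]$. There are a unique $\lambda>0$ and a unique conformal map $\zeta(w)=w+O(1/w)$ of $\{|w|^2>\lambda\}$ onto the complement of the star. The function $F=\zeta^n$ is a Laurent polynomial in $w$, real on the circle $|w|^2=\lambda$, with critical values $(-1)^j\rho_j$ (Lemma \ref{star}). We denote these objects by $\lambda_\brho$ and $F_\brho$.

\smallskip\noindent{\bf Profiles.}
Let $\Gamma$ be adapted. A \emph{system of profiles} consists of smooth, connected, properly embedded curves $L_j$ in the half-plane $\{(x,\rho):\rho>0\}$ such that
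\begin{itemize}
\item $L_j$ is invariant under the shifts of $x$ by $\alpha_j(\Gamma)$ and is not a horizontal line;
\item $L_{j+n}$ is the image of $L_j$ under $x\mapsto-x$.
\end{itemize}
For instance, $L_0,\dots,L_{n-1}$ may be graphs of positive nonconstant periodic functions. Let $\mathbf 1_j$ be the indicator function of the open region above $L_j$, and set
\[
N_j(x,\rho)=\int_0^x\mathbf 1_j(x',\rho)\,dx',\qquad
M_j(\rho)=\lim_{x\to\infty}\frac{N_j(x,\rho)}x .
\]
For a graph, $M_j$ is the distribution function of its height. The system is \emph{balanced} if $M_{j+2}=M_j$ almost everywhere for all $j$. For $n=3$ this means $M_0=M_1=M_2$.

\smallskip\noindent{\bf The integral equations.}
Write $L^2=L^2(0,\infty)$ and
\[
(\sS v)(\rho)=\frac1\pi\int_0^\infty\frac{v(s)}{\rho+s}\,ds .
\]
Given a balanced system, we define functions $\kappa_j(\rho)>0$ by
\begin{equation}\label{kappa}
\kappa_j=\cos\tfrac\pi n\cdot\sS(M_{j+1}\kappa_{j+1}),\qquad \kappa_j-\rho^a\in L^2 .
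\end{equation}
Then, for each $z\in\cc$, we define functions $X_j(z,\rho)=-X_{j+n}(z,\rho)$ by
\begin{equation}\label{main}
\kappa_jX_j=\tfrac12\,\sS(v_{j-1}+v_{j+1}),\qquad
v_j=\kappa_jN_j(X_j,\rho),\qquad
\kappa_jX_j-\alpha_j(z)\rho^a\in L^2 .
\end{equation}
Both equations always have exactly one solution (Lemma \ref{solv}). The system of profiles is \emph{regular} if, for all $z$ and $j$, the curve $x=X_j(z,\rho)$ meets $L_j$ in a single point and does so transversally. We denote the height of this point by $\rho_j(z)$.

\subsection{Main theorems}

\begin{thm}\label{th1}
Every metric of degree $n\geq3$ on the torus comes from a regular balanced system of profiles. More precisely, $n\in\{3,4,6\}$, and after a rotation of the coordinate $z$ the lattice $\Gamma$ is adapted and there is a regular balanced system such that
\begin{equation}\label{metric}
g=\lambda_{\brho(z)}\,dz\,d\bar z .
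\end{equation}
On the unit cotangent bundle, every polynomial integral of $g$ is a polynomial in
\begin{equation}\label{integral}
F=F_{\brho(z)}(p_x-ip_y).
\end{equation}
\end{thm}

\begin{thm}\label{th2}
Let $n\in\{3,4,6\}$ and let $\Gamma$ be adapted. For every regular balanced system of profiles, \eqref{metric} is a smooth metric of degree $n$ on $\cc/\Gamma$, and \eqref{integral} is the restriction of an integral of degree $n$ to the unit cotangent bundle. Different systems give different pairs $(g,F)$.
\end{thm}

Regularity only needs to be tested for $z$ in a fundamental domain. It holds automatically for profiles of small slope.

\begin{prop}\label{slope}
For every $R>1$ there is $\delta=\delta(n,\Gamma,R)>0$ such that every balanced system of graphs $\rho=r_j(x)$ with $1\leq r_j\leq R$ and $|r_j'|<\delta$ is regular.
\end{prop}

\noindent{\bf Remarks. 1.} The metric determines the integral \eqref{integral} up to an additive constant, and uniquely if $n=3$. This constant and the choice of the coordinate $z$ are therefore the only redundancy in the description.

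\noindent{\bf 2.} For $n=2$ the star gives $4\lambda=\rho_0+\rho_1$, and the choice $\rho_j=r_j(\alpha_j(z))$ gives the Liouville metrics. For $n\geq3$, and profiles which are graphs, this formula becomes $\rho_j=r_j(X_j(z,\rho_j))$.

\subsection{Motivation and history}
By a theorem of Kolokoltsov \cite{Kol}, the sphere and the torus are the only closed orientable surfaces which carry metrics with nontrivial polynomial integrals. On both, the metrics of degree $1$ and $2$ have been classified \cite{Kol,BMF}. They depend on one and on two functions of one variable, respectively. The classification in higher degree is a problem in the list \cite[\S3.1]{BMMT}.

Our starting point is the paper of Matveev and Shevchishin \cite{MS}. They found differential invariants which detect whether a given metric has a cubic integral with a given leading coefficient. They noted that no description of all such metrics was available, although formal theory predicts three functions of one variable, and they proposed the torus as a place to apply their equations. The case $n=3$ of our theorems gives all solutions of this problem on the torus.

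The conjecture of Bolsinov, Kozlov and Fomenko \cite{BKF} says that there are no metrics of degree $\geq3$ on the torus. By Theorem \ref{th2} and Proposition \ref{slope} it does not hold. Our main concern is completeness: Theorem \ref{th1} accounts for every metric that violates it.

\subsection{Previous results in this field}
Nonexistence results were obtained for conformal factors which are trigonometric polynomials \cite{KD}, and for integrals of low degree of natural systems on flat tori; see \cite{DK} and the references in \cite{BMMT}.

The closest work is that of Bialy and Mironov. In \cite{BM1} they showed that the equations for a polynomial integral form a semi-Hamiltonian system. Its Riemann invariants are the fibrewise critical values of the integral, and its conservation laws come from the closed forms defined by invariant tori. We use both ideas. In \cite{BM2} they determined the solutions in the elliptic regions for degrees $3$ and $4$, which left the hyperbolic case open. Local solutions were studied by Pavlov and Tsarev \cite{PT} with the generalised hodograph method \cite{Ts}.

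Several other tools have precedents. Slit maps were related to systems of hydrodynamic type by Gibbons and Tsarev \cite{GT}. Complex directions over a real surface are the basis of the transport twistor space of Bohr and Paternain \cite{BP}. Equation \eqref{main} has the same form as the integral equation by which Doyon, Spohn and Yoshimura \cite{DSY} solve the equations of generalised hydrodynamics. No results of these papers are needed in the proofs.

\section{Complex calculus and the integral equations}

\subsection{The principal equation}
Put $w=p_x-ip_y$. The unit cotangent bundle is $U=\{|w|^2=\lambda(z)\}\subset T\times\cc^*$. Substituting $\bar w=\lambda/w$, we identify homogeneous polynomials of degree $k$ with Laurent polynomials $F=\sum F_l(z)w^l$ which are real on $U$ and contain only the powers $l=k,k-2,\dots,-k$. The geodesic flow is a reparametrisation of $\dot z=\bar w$, $\dot w=\lambda_z$. Hence $F$ is an integral if and only if
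\begin{equation}\label{princ}
\frac\lambda w\,\partial_zF+w\,\partial_{\bar z}F+\lambda_z\,\partial_wF=0 .
\end{equation}
The highest power $d$ which occurs in $F$ is its \emph{order}. Integrals of order $0$ are constant, so the degree of $g$ is the least positive order of an integral. By \eqref{princ}, the coefficient $F_d$ is holomorphic (this is the observation of Birkhoff and Kolokoltsov). On the torus it is therefore a constant.

To a nowhere vanishing function $\sigma(z)$ we attach the form
\[
\theta_\sigma=\sigma\,dz+\frac\lambda\sigma\,d\bar z .
\]
If $\sigma(z)$ is a simple root of $F=\mathrm{const}$, then implicit differentiation shows that \eqref{princ} holds along $w=\sigma(z)$ if and only if $\theta_\sigma$ is closed.

\subsection{Stars}
In this paragraph the point $z$ is fixed.

\begin{lem}\label{star}
The pairs $(\lambda_\brho,F_\brho)$ are exactly the pairs $(\lambda,F)$ in which $F=w^n+\dots$ has the parity of $n$, is real on $|w|^2=\lambda$, and has $2n$ distinct zeros on this circle. They depend smoothly on $\brho$.
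\end{lem}

\begin{proof}
The map $\zeta$ of a star is odd, and $\zeta^n$ is real on the circle. By reflection, $\zeta^n$ is a Laurent polynomial. It vanishes at the $2n$ points which correspond to the centre of the star.

Conversely, let $F$ be as stated. It has $2n$ critical points in $\cc^*$, so there is exactly one, and it is simple, between any two consecutive zeros. The function $F^{1/n}$ is holomorphic outside the circle and its boundary values run once around a star. By the argument principle it is the conformal map of this star.

These pairs form a manifold of dimension $n$. If a variation $\delta F$ preserves the critical values, then the polynomial $w^n\delta F$ of degree $\leq2n-2$ has $2n$ zeros. So $\delta F=0$, and $\delta\lambda=0$ because $F_{-n}=\lambda^n$. Thus $(\lambda,F)\mapsto\brho$ is a diffeomorphism.
\end{proof}

Let $w(\zeta)$ be the inverse of $\zeta(w)$, and put $\theta(\zeta)=\theta_{w(\zeta)}$. The \emph{$j$-th ray} is the curve $w(\eps^ju^{1/n})$, $u>\rho_j$. It starts at a critical point $w_j$ of $F$. Outside the circle, $F$ is real exactly on the $2n$ rays. For $u>0$ define real covectors
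\begin{equation}\label{tau}
\tau_j(u)=\Im\theta(\eps^ju^{1/n})=\Big(1-\frac\lambda{|w|^2}\Big)\Im(w\,dz),\qquad w=w(\eps^ju^{1/n}).
\end{equation}
They vanish for $u\leq\rho_j$. For $u\geq\rho_j$ they equal $\sqrt{u-\rho_j}$ times a smooth function of $(\brho,u)$, and $\tau_j=u^{1/n}d\alpha_j+O(u^{-1/n})$.

\subsection{Solvability}
Let $\calv$ be the Hilbert space of tuples $(v_j)$ with $v_j\in L^2$ and $v_{j+n}=-v_j$. Put
\[
(\sK v)_j=\tfrac12\,\sS(v_{j-1}+v_{j+1}).
\]
The Mellin transform turns $\sS$ into multiplication by $1/\cosh\pi t$, so $0\leq\sS\leq1$ on $L^2$. On antiperiodic sequences, averaging over the two neighbours has eigenvalues $\cos(k\pi/n)$ with $k$ odd. Therefore
\begin{equation}\label{spec}
-1\leq\sK\leq\cos\tfrac\pi n\quad\text{on }\calv .
\end{equation}
Moreover, $\cos\frac\pi n\cdot\sS\rho^a=\rho^a$ and
\begin{equation}\label{alpha}
\alpha_{j-1}+\alpha_{j+1}=2\cos\tfrac\pi n\cdot\alpha_j .
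\end{equation}
Hence $y^0=(\alpha_j(z)\rho^a)$ satisfies $\sK y^0=y^0$.

By a \emph{cutoff} we mean an operator $(\sN y)_j(\rho)=\nu_j(y_j(\rho),\rho)$ which preserves antiperiodicity and has the following properties: $\nu_j(\cdot,\rho)$ is nondecreasing, $1$-Lipschitz and zero at $0$; it vanishes for small $\rho$; and it is the identity for large $\rho$. With $y_j=\kappa_jX_j$ and $\nu_j(y,\rho)=\kappa_jN_j(y/\kappa_j,\rho)$, equation \eqref{main} reads
\begin{equation}\label{fixed}
y=\sK\,\sN y,\qquad y\in y^0+\calv .
\end{equation}

\begin{lem}\label{solv}
{\bf(a)} For every cutoff, \eqref{fixed} has a unique solution $y$, and $y-y^0\in\calv$ is Lipschitz in $z$. If $y'$ is the solution for another cutoff $\sN'$, then $\|y-y'\|\leq C_n\|\sN y-\sN'y\|$.

\noindent{\bf(b)} For a balanced system, \eqref{kappa} has a unique solution. It is positive and satisfies $\kappa_{j+2}=\kappa_{j+n}=\kappa_j$. The solution of \eqref{main} satisfies $X_j(0,\rho)=0$ and
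\begin{equation}\label{period}
X_j(z+\gamma,\rho)=X_j(z,\rho)+\alpha_j(\gamma),\qquad\gamma\in\Gamma .
\end{equation}
\end{lem}

\begin{proof}
(a) For $h=y-y^0$ the equation is equivalent to
\[
h=(2-\sK)^{-1}\sK\big[(2\sN-1)(y^0+h)-y^0\big].
\]
The bracket lies in $\calv$, is $1$-Lipschitz in $h$ and is Lipschitz in $z$. By \eqref{spec}, the operator in front of it has norm less than $1$. All claims follow from the contraction principle.

(b) Equation \eqref{kappa} is a contraction with constant $\cos\frac\pi n$, and the iterates starting from $\rho^a$ are positive. Their limit is nonnegative and nonzero, hence positive by the equation. The symmetries of $\kappa_j$ and the value at $z=0$ follow from uniqueness. Adding $\alpha_j(\gamma)$ to $X_j$ adds $\alpha_j(\gamma)M_j\kappa_j$ to $v_j$. By balance, \eqref{kappa} and \eqref{alpha}, this turns the solution at $z$ into the solution at $z+\gamma$.
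\end{proof}

\subsection{The linear equation of a star}
We use the Abel transform
\[
(\sA v)(u)=c\int_0^u\frac{v(\rho)}{\sqrt{u-\rho}}\,d\rho ,
\]
with $c>0$ chosen so that $\sA\rho^a=u^{1/n}$. Since $\sA^2v=\pi c^2\int_0^uv$, it is injective. Given a star, let $\chi_j$ be the indicator function of $(\rho_j,\infty)$, and define covectors
\begin{equation}\label{omega}
\omega_j(\rho)=\frac1{4\pi c}\int_0^\infty\frac{\tau_{j-1}(s)+\tau_{j+1}(s)}{(\rho+s)^{3/2}}\,ds .
\end{equation}
They are smooth in $(\brho,\rho)$ and analytic in $\rho$. The next lemma is the link between stars and equation \eqref{main}.

\begin{lem}\label{linear}
Let $n\in\{3,4,6\}$. For every star,
\begin{equation}\label{lin}
\tau_j=\sA(\chi_j\omega_j),\qquad \omega=\sK(\chi\omega),\qquad \omega_j-\rho^ad\alpha_j\in L^2 .
\end{equation}
Moreover, $\omega_j(\rho)$ is positive on the vector $e_j=i\eps^{-j}$ for every $\rho>0$.
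\end{lem}

\begin{proof}
Evaluate all covectors on a fixed real vector. In the upper half-plane consider the holomorphic function
\[
Y(u)=\frac1{2i}\Big(\theta(\eps^ju^{1/n})-\overline{\theta(\eps^j\bar u^{1/n})}\Big).
\]
For $u>0$ we have $\Re Y(u)=\tau_j(u)$ and $\Re Y(-u)=\frac12(\tau_{j-1}+\tau_{j+1})(u)$. For $u>\rho_j$ the value $Y(u)$ is real. Let $\rho,\rho'>\rho_j$. The function $Y(u)\big((u-\rho)^{-1/2}-(u-\rho')^{-1/2}\big)$ is $O(|u|^{1/n-3/2})$, so its integral over $\rr$ vanishes. The imaginary part of this identity shows that
\[
\int_0^\rho\frac{\tau_j(u)\,du}{\sqrt{\rho-u}}
+\frac12\int_0^\infty(\tau_{j-1}+\tau_{j+1})(s)\Big(\frac1{\sqrt{\rho+s}}-\frac1{\sqrt{\rho'+s}}\Big)ds
\]
does not depend on $\rho>\rho_j$. Differentiating, we get $(\sA\tau_j)'=\pi c^2\omega_j$ for $\rho>\rho_j$. The function $\sA\tau_j$ is continuous and vanishes for $\rho\leq\rho_j$. Hence $\sA\tau_j=\sA^2(\chi_j\omega_j)$, which is the first identity in \eqref{lin}. To get the second, substitute the first into \eqref{omega} and use
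\[
\int_{t}^\infty\frac{ds}{\sqrt{s-t}\,(\rho+s)^{3/2}}=\frac2{\rho+t}.
\]
The same calculation shows that the terms $s^{1/n}d\alpha_{j\pm1}$ of $\tau_{j\pm1}$ contribute $\rho^ad\alpha_j$ to \eqref{omega}. The rest is $O(\rho^{-1/2-1/n})$, and $\omega_j$ is bounded near $0$. This gives the third statement.

By symmetry it suffices to prove positivity for $j=0$. In view of \eqref{tau} and \eqref{omega}, it is enough to show that the rays $\pm1$ lie in the half-plane $\Re w>0$. They do so near infinity, so we must show that they miss the imaginary axis. Rescale so that $\lambda=1$, and let $t>1$.

For $n=3$ we have $F=w^3+bw+\bar bw^{-1}+w^{-3}$. Here $|b|<3$, because $-b$ is a sum of three distinct numbers of modulus one. Thus
\[
\Im F(\pm it)=\mp(t-t^{-1})(t^2+1+t^{-2}-\Re b)\neq0 ,
\]
and the imaginary axis meets no ray.

For $n=4,6$, the function $\Im F(\pm it)$ is a linear combination of the $t^k-t^{-k}$ with $k$ even, $0<k<n$. If it vanishes identically, the two half-axes are the rays $\pm n/2$. Otherwise it has at most $n/2-2$ zeros with $t>1$. But a half-axis which comes from infinity and reaches the ray $1$ or $-1$ must meet at least $n/2-1$ rays.
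\end{proof}

\section{Complex eikonals and the normal form of the integral}

In this section $g$ is any metric on $T$ with an integral $F$ of order $d\geq1$. We write $D_z=\{w:|w|^2>\lambda(z)\}$.

\subsection{Eikonals}

\begin{defi}
An \emph{eikonal} is a H\"older continuous function $\sigma:T\to\cc$ such that $|\sigma|^2\geq\lambda$ and $\theta_\sigma$ is closed in the sense of distributions. It is \emph{strict} if $|\sigma|^2>\lambda$ everywhere, and \emph{real} if $|\sigma|^2=\lambda$ everywhere. We identify it with its graph.
\end{defi}

\begin{lem}\label{two}
Let $\sigma\neq\sigma'$ be eikonals and $\eta=\theta_\sigma-\theta_{\sigma'}$.

\noindent{\bf(a)} If $\sigma$ is strict, then $\sigma-\sigma'$ has no zeros, and the periods of $\eta$ over a basis of $\Gamma$ are linearly independent over $\rr$.

\noindent{\bf(b)} If $\eta$ has zero period over some $\gamma\neq0$, then $\sigma=\sigma'$ wherever one of them is not on $U$. In particular, $\eta$ is real.

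\noindent{\bf(c)} The periods of $\theta_\sigma$ are all real if and only if $\sigma$ is real.
\end{lem}

\begin{proof}
We have $\eta=(\sigma-\sigma')(dz+\mu\,d\bar z)$ with $\mu=-\lambda/(\sigma\sigma')$. In case (a), $\mu$ is H\"older and $|\mu|<1$. By the existence of isothermal coordinates for H\"older metrics \cite{Ch}, $\mu$ defines a complex structure on $T$. For this structure $\eta$ is a nonzero holomorphic form on a torus, and (a) follows.

The area of the parallelogram spanned by the periods of $\eta$ equals $\frac i2\int\eta\wedge\bar\eta=\int|\sigma-\sigma'|^2(1-|\mu|^2)\,dx\,dy$. This gives (b). The same identity for $\theta_\sigma$ gives (c).
\end{proof}

\begin{lem}\label{family}
There is a family of eikonals $\sigma_\xi$, $|\xi|\geq1$, continuous in the uniform topology and independent of the choice of $F$, with the following properties.

\noindent{\bf(a)} The strict eikonals are exactly the $\sigma_\xi$ with $\xi$ in $\Sigma=\{|\xi|>1\}$.

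\noindent{\bf(b)} For each $z$, the map $\xi\mapsto\sigma_\xi(z)$ is odd, maps $\overline\Sigma$ onto $\overline{D_z}$, and is holomorphic and injective on $\Sigma$. At infinity $\sigma_\xi=C\xi+O(1)$ with a constant $C>0$.

\noindent{\bf(c)} $F(z,\sigma_\xi(z))=f(\xi)$, where $f$ is a Laurent polynomial of order $d$, real on $|\xi|=1$.
\end{lem}

\begin{proof}
Call an eikonal \emph{level} if $F$ is constant on it. A continuous root of a monic polynomial of degree $2d$ with Lipschitz coefficients is H\"older with exponent $1/(2d)$, and the constant depends only on the bounds for the coefficients. So the level eikonals with values in a compact set form a compact family.

For nonreal $t$, the equation $F=t$ has no roots on $U$, and thus has exactly $d$ roots in each $D_z$. Fix $z_0$, and let $B$ be the finite set of critical values of $F(z_0,\cdot)$. Consider the set of $t\in\cc\setminus(\rr\cup B)$ for which there are $d$ distinct level eikonals with value $t$. By Lemma \ref{two}(a) they are simple roots at every point, so this set is open. It contains all large nonreal $t$ because $F_d$ is constant. It is closed by compactness, since the limits stay distinct at $z_0$. So it is all of $\cc\setminus(\rr\cup B)$. Taking limits once more, we see that a level eikonal passes through every point $(z,w)$ with $w\in\overline{D_z}$. By Lemma \ref{two}(a), every strict eikonal is then level.

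Let $\mathcal E$ be the set of strict eikonals. Evaluation at $z$ is injective on $\mathcal E$. If $\sigma\in\mathcal E$ and $w\to\sigma(z)$, then the level eikonals through $(z,w)$ converge to $\sigma$. So evaluation is a homeomorphism onto an open subset of $D_z$. This subset contains a neighbourhood of infinity and the dense set $\{F\notin\rr\}$, whose components are unbounded. Hence $\mathcal E$ is connected. The transition maps between different $z$ preserve $F$, so they are holomorphic. Thus $\mathcal E$ is a Riemann surface, defined without reference to $F$.

A Jordan curve in $\mathcal E$ gives a Jordan curve in each $D_z$. Let $\Delta_z$ be the component of its complement which does not contain the circle. A level eikonal which passes through $\Delta_{z_0}$ cannot cross these curves. It therefore stays in $\Delta_z$ for all $z$, and is strict. So $\mathcal E\cup\{\infty\}$ is simply connected. Let $\xi:\mathcal E\to\Sigma$ be the Riemann map normalised by $C>0$. It is odd, since $\sigma\mapsto-\sigma$ is an involution of $\mathcal E$.

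A level eikonal which is not strict has a real value. So $\Im f\to0$ as $|\xi|\to1$, and (c) follows by reflection. As $\xi$ tends to a boundary point $\xi_0$, the cluster set of $\sigma_\xi(z)$ is connected and consists of roots of $F=f(\xi_0)$. It is a single point, so the family extends continuously to $\overline\Sigma$.
\end{proof}

For $\gamma\in\Gamma$ let $J_\gamma(\xi)$ be the period of $\theta_{\sigma_\xi}$ over $\gamma$. Let $\Pi(\xi)$ be the real linear form $\gamma\mapsto\Im J_\gamma(\xi)$. By Lemma \ref{two}, both $J_\gamma$ (for $\gamma\neq0$) and $\Pi$ are injective on $\Sigma$, and $\Pi(\xi)=0$ exactly when $\sigma_\xi$ is real. At infinity $J_\gamma=C\gamma\xi+O(1)$.

\subsection{Folds}
A real number is \emph{generic} if it is a regular value of both $F|_U$ and $f$. By Sard's theorem such numbers are dense. We also call points generic if the value of $F$ or $f$ at them is generic.

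\begin{lem}\label{fold}
Let $t$ be generic. The points of $U$ with $F=t$ and $F_w=0$ form closed curves, which we call \emph{folds}. Along them $F_{ww}\neq0$. If $|\xi|=1$, $f(\xi)=t$ and $\sigma_\xi$ is not real, then $\sigma_\xi$ contains a fold, and every fold arises in this way. The projection of this fold to $T$ is a simple closed curve of length $\frac12|J_\gamma(\xi)|$, where $\gamma$ is its class, and $J_\gamma(\xi)$ is real. In particular, $\gamma\neq0$.
\end{lem}

\begin{proof}
Take the geodesic issuing from a point of $U$ with $F=t$ and $F_w=0$. Let $G(s,\varphi)$ be the value of $F$ on its momentum at time $s$, rotated through the angle $\varphi$. Then $G(s,0)=t$ and $G(0,\varphi)=t+b_1\varphi^{k+1}+\dots$ with $b_1\neq0$, $k\geq1$. The geodesic vector field, the vertical vector field and their commutator span $TU$, and $dF\neq0$. Hence $b_0=G_{s\varphi}(0,0)\neq0$. As $\delta\to0$,
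\[
\delta^{-k-1}\big(G(\pm\delta^k,\delta\psi)-t\big)\longrightarrow\pm b_0\psi+b_1\psi^{k+1}.
\]
If $k\geq2$, then for one of the signs the limit has a nonreal critical value. The polynomials $F(z,\cdot)$ then have infinitely many different nonreal critical values. This is impossible, since by Lemma \ref{family} these are critical values of $f$ or their conjugates. So $k=1$.

The nearby critical value $r(z)$ is thus smooth, and $dr\neq0$ because $t$ is regular. The fold lies over the curve $r=t$. The two nearby roots of $F=t$ lie on $U$ on one side of this curve, and off $U$ on the other side. By continuity, a level eikonal through one point of a fold contains the whole fold, and it is neither real nor strict. Conversely, a simple root on $U$ stays on $U$. So an eikonal which is neither real nor strict meets a fold at each point where it leaves $U$.

By \eqref{princ}, $dr$ vanishes on the velocity $\bar w$. So the projection of the fold is tangent to this velocity, and along it $\theta_{\sigma_\xi}=2(p_xdx+p_ydy)$ is $\pm2$ times the length element.
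\end{proof}

\begin{lem}\label{unique}
If $|\xi|=1$ and $\xi$ is generic, then $\sigma=\sigma_\xi$ is the only eikonal with its periods.
\end{lem}

\begin{proof}
Let $\sigma'$ have the same periods. Then $\eta=\theta_\sigma-\theta_{\sigma'}$ is exact. By Lemma \ref{two}(b) it vanishes outside the set $Z$ where both eikonals lie on $U$. For $s>1$ close to $1$, the derivative of our family of closed forms with respect to $f$ at the point $s\xi$ is
\[
\beta_s=\frac1{F_w}\Big(dz-\frac\lambda{w^2}\,d\bar z\Big),\qquad w=\sigma_{s\xi}(z).
\]
It is closed, so $\int\eta\wedge\beta_s=0$. Let $s\to1$. The difference $f(s\xi)-f(\xi)$ is asymptotically imaginary. So near a fold $|F_w|\geq\mathrm{const}\cdot|r(z)-f(\xi)|^{1/2}$, while on the rest of $Z$ the function $|F_w|$ is bounded below. By dominated convergence,
\[
0=\int_Z\eta\wedge\beta_1=-\int_Z\frac{|\sigma-\sigma'|^2}{\sigma F_w(z,\sigma)}\,dz\wedge d\bar z .
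\]
On $U$ the quantity $wF_w$ is imaginary. On $Z$, away from the folds, its imaginary part has the sign of $\Im f(s\xi)$, because $\sigma_{s\xi}$ lies outside the circle. Hence $\sigma=\sigma'$.
\end{proof}

\subsection{Reflections}

\begin{lem}\label{refl}
Let $\gamma$ be the class of a fold, and let $R_\gamma$ be the reflection of the $\xi$-plane in the line $\rr\bar\gamma$. Then $J_\gamma\circ R_\gamma=\overline{J_\gamma}$ and $f\circ R_\gamma=\bar f$.
\end{lem}

\begin{proof}
Let $(z_1,w_1)$ be a point of the fold and $t_1=F(z_1,w_1)$. For nonreal $t$ near $t_1$, exactly one root of $F(z_1,\cdot)=t$ near $w_1$ lies in $D_{z_1}$. Let $\xi(t)\in\Sigma$ be the corresponding point. When $t$ tends to a real value $t'$ near $t_1$, every limit of $\sigma_{\xi(t)}$ stays close to $w_1$ near $z_1$, by equicontinuity. It therefore contains the nearby fold of level $t'$. So $J_\gamma(\xi(t))$ has the same real limit from both sides, and $J_\gamma(\xi(\bar t))=\overline{J_\gamma(\xi(t))}$.

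This gives a germ of an antiholomorphic map $R$ with $J_\gamma\circ R=\overline{J_\gamma}$ and $f\circ R=\bar f$. Each component of $\Sigma\setminus f^{-1}(\rr)$ is a branched covering of a half-plane, so we can continue $R$ to infinity. There $J_\gamma$ is a coordinate, so $R$ extends to a full neighbourhood of infinity. Continuing back, we define $R$ on all of $\Sigma\setminus f^{-1}(\rr)$. It is single-valued because $J_\gamma$ is injective. Since $\bar R$ is a locally bounded algebraic function, it has continuous one-sided limits along the arcs of $f^{-1}(\rr)$.

Let $\xi_\pm\in\overline\Sigma$ be the two limits of $R$ at a generic point $\xi_0\in\Sigma$ of such an arc. Then $J_\gamma(\xi_\pm)=\overline{J_\gamma(\xi_0)}$. We claim that $\sigma_{\xi_+}=\sigma_{\xi_-}$. If one of the two is strict, this follows from Lemma \ref{two}(a). If $J_\gamma(\xi_0)$ is real, then both equal $\sigma_{\xi_0}$ by the same lemma. In the remaining case $\sigma_{\xi_+}$ contains a fold. Its class $\gamma'$ is independent of $\gamma$, since $J_{\gamma'}(\xi_+)$ is real and $J_\gamma(\xi_+)$ is not. By Lemma \ref{two}(b) and continuity, $\sigma_{\xi_-}$ contains the same fold. So all periods agree, and the claim follows from Lemma \ref{unique}.

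Thus $\xi\mapsto\sigma_{R\xi}(z)$ extends continuously, hence antiholomorphically, across the arcs. By the open mapping theorem its values lie in $D_z$. As this holds for every $z$, the map $R$ extends to an anticonformal involution of $\Sigma$. It fixes infinity, so it is a reflection in a line. The asymptotics of $J_\gamma$ identifies this line.
\end{proof}

We call the lines $\rr\bar\gamma$ of Lemma \ref{refl} \emph{mirrors}. The polynomial $f$ is real on each of them, so their number $m$ is at most $d$. By Lemma \ref{fold} and continuity, $\Pi$ maps the unit circle into the union of the $m$ lines annihilating the classes of folds, and it takes a nonzero value on each of these lines. Hence the mirrors do not depend on $F$.

\subsection{Bands and gaps}

\begin{prop}\label{normal}
The degree of $g$ is $\max(m,1)$. Suppose that it is $n\geq3$. Then $n\in\{3,4,6\}$, and after a rotation of $z$ the lattice is adapted and there are smooth positive nonconstant functions $\rho_j$ on $T$ such that:

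\noindent{\bf(a)} $\lambda=\lambda_{\brho(z)}$, the function $F_{\brho(z)}$ is an integral, and every integral is a polynomial in it;

\noindent{\bf(b)} for every $u>0$ the $1$-form $\tau_j(u)$ is closed, and its periods are proportional to $\alpha_j$.
\end{prop}

\begin{proof}
\emph{Step 1: the mirrors are equally spaced.} Let $m\geq2$. The mirrors cut $\Sigma$ into $2m$ open sectors. By injectivity, $J_\gamma$ is real in $\Sigma$ only on the mirror $\rr\bar\gamma$. So $\Pi$ maps a sector $Q$ into one of the open cones cut out by the $m$ lines above, and it maps $\partial Q$ into the boundary of this cone. Being injective and proper, it is a homeomorphism of $Q$ onto the cone. The set $\overline Q\cap\Pi^{-1}(0)$ is then a decreasing intersection of compact connected sets, namely the closures of the preimages of small neighbourhoods of the vertex. So it is an arc or a point of the unit circle. We call it a \emph{band}.

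The open arcs between consecutive bands are the \emph{gaps}. There is one for each half-mirror, and it consists of the points of the circle at which $\Pi$ lies on the corresponding open half-line. It is nonempty because $\Pi$ is odd and takes a nonzero value on each line. If $\xi$ lies in a gap belonging to $\rr\bar\gamma$, then $J_\gamma(R_\gamma\xi)=J_\gamma(\xi)$. So $\Pi(R_\gamma\xi)=\Pi(\xi)$ by Lemma \ref{two}(b), and the gap is symmetric about its mirror. The other gaps make up the subset $\{\Im J_\gamma\neq0\}$ of the circle, which is also invariant under $R_\gamma$. Hence $R_\gamma$ permutes the gaps, their midpoints, and the mirrors. It follows that the mirrors are equally spaced. We rotate $z$ so that $\rr$ is one of them. We do the same if $m=1$.

\emph{Step 2: the degree.} Put $n=\max(m,1)$ and $f^*=\xi^n+\xi^{-n}$. This function is invariant under all $R_\gamma$. Define $F^*(z,\sigma_\xi(z))=f^*(\xi)$ for $\xi\in\Sigma$. For fixed $z$, this is a locally bounded algebraic function on each component of $D_z\setminus F^{-1}(\rr)$.

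Let $w_0\in D_z$ be a generic point of an arc of $F^{-1}(\rr)$ at which $F^*$ is not yet defined. Let $\xi$ be the limit of the parameter from one side. Then $\sigma_\xi$ contains a fold, of class $\gamma$ say. Lemma \ref{two}(b) gives $\sigma_{R_\gamma\xi}(z)=w_0$. Since $R_\gamma$ changes the sign of $\Im f$, the point $R_\gamma\xi$ is the limit from the other side. So $F^*$ extends continuously across the arcs, and is holomorphic in $D_z$. Its boundary values are real. Hence it is a Laurent polynomial of order and parity $n$. For large $\xi$ the eikonals $\sigma_\xi$ are smooth, and $F^*$ is constant on them. So its coefficients are smooth and it satisfies \eqref{princ}. Since every nontrivial integral has order at least $n$, the degree of $g$ is $n$.

For any integral, $f$ is real on the circle and on all mirrors, so it is a polynomial in $f^*$. From now on we assume $n\geq3$, and take for $F$ the multiple of $F^*$ with leading coefficient $1$.

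\emph{Step 3: the lattice.} The half-mirrors are $\rr_+\eps^j$. The corresponding classes of folds lie in $\ker\alpha_j$, so $\Gamma$ is adapted. Each $\alpha_j$ is thus a real multiple of a form which is rational on $\Gamma$. For $n\geq4$ the cross-ratio of the four lines $\rr\alpha_{-1},\dots,\rr\alpha_2$ is then rational. By \eqref{alpha} this means that $4\cos^2\frac\pi n$ is rational, so $n=4$ or $6$.

\emph{Step 4: no band is a point.} Suppose that two consecutive gaps have a common endpoint $\xi_0$. Generic points of the first gap give folds whose projections are simple closed curves in a fixed class $\gamma$, of length $\frac12|J_\gamma(\xi)|$. As $\xi\to\xi_0$, a subsequence converges to a closed curve of length at most $\frac12|J_\gamma(\xi_0)|$. The form $\frac12\theta_{\sigma_{\xi_0}}$ is real and closed, and has norm $1$. So it calibrates the limit curve, which is therefore a geodesic with momentum $\sigma_{\xi_0}$. The second gap gives such a closed geodesic in an independent class. The two geodesics intersect and have the same momentum at the intersection point. This is impossible.

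\emph{Step 5: the stars.} The reflections permute the bands transitively, so $f$ has the same range on all of them. If $n$ is even, we add a constant to $F$ so that $f$ vanishes at an interior point of each band. If $n=3$, this holds already, because the reflections together with $\xi\mapsto-\xi$ permute the gaps transitively. Near these $2n$ zeros the map $\xi\mapsto\sigma_\xi(z)$ sends the circle to the circle, and so extends conformally by reflection. As it is injective on $\Sigma$, the images of the zeros are distinct. By Lemma \ref{star} we obtain (a), with smooth $\rho_j$.

Now $f$ maps each closed sector homeomorphically onto a closed half-plane. For $u>0$, the function $z\mapsto w(\eps^ju^{1/n})$, taken as a limit from either side, is thus an eikonal $\sigma_\xi$. Here $\xi$ lies on the $j$-th half-mirror, in the $j$-th gap, or in a band. In all three cases $\Pi(\xi)\in\rr\alpha_j$, which proves (b). If $\rho_j$ were constant, all these eikonals would be strict or real. But those in the gap are neither.
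\end{proof}

\section{Proof of Theorem 1.1}

Let $g$ have degree $n\geq3$, and take the functions $\rho_j(z)$ of Proposition \ref{normal}. It remains to construct the profiles. The covectors $\omega_j(\rho)$ of the stars $\brho(z)$ are now smooth $1$-forms on $T$, and they are closed by \eqref{omega}. For large $\rho$ we have $\pi c^2\omega_j=(\sA\tau_j)'$, so their periods are proportional to $\alpha_j$. By analyticity this holds for all $\rho>0$:
\[
\int_\gamma\omega_j(\rho)=\kappa_j(\rho)\,\alpha_j(\gamma),\qquad\gamma\in\Gamma .
\]
Here $\kappa_j(\rho)$ is the mean value of $\omega_j(\rho)(e_j)$ over $T$. By Lemma \ref{linear} it is positive, and $\kappa_j-\rho^a\in L^2$. Define
\[
X_j(z,\rho)=\frac1{\kappa_j(\rho)}\int_0^z\omega_j(\rho),\qquad
\Psi_j(z,\rho)=(X_j(z,\rho),\rho).
\]
Then \eqref{period} holds, and $X_j$ has positive derivative in the direction $e_j$. So $X_j(\cdot,\rho)$ maps each line parallel to $e_j$ diffeomorphically onto $\rr$. Consequently $\Psi_j:\cc\times\rr_+\to\rr\times\rr_+$ is a submersion with connected fibres, and it restricts to a diffeomorphism on $\rr e_j\times\rr_+$.

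We claim that the graph $\{\rho=\rho_j(z)\}$ is a union of fibres of $\Psi_j$. Letting $u$ decrease to $\rho_j$ in $\tau_j=\sA(\chi_j\omega_j)$ and using \eqref{tau}, we see that $\omega_j(\rho_j)$ is proportional to $\Im(w_j\,dz)$. So its kernel is spanned by the vector $\bar w_j$. By \eqref{princ}, $d\rho_j$ vanishes on this vector. Thus the fibres are tangent to the graph, and the claim follows.

Let $L_j$ be the image of the graph. It is a smooth, connected, properly embedded curve. It is invariant under $\alpha_j(\Gamma)$, and it is not horizontal because $\rho_j$ is not constant. Since $X_{j+n}=-X_j$, we obtain a system of profiles. By the claim,
\[
\mathbf 1_j(X_j(z,\rho),\rho)=\chi_j(z,\rho),
\]
and the curve $x=X_j(z,\rho)$ meets $L_j$ only at the height $\rho_j(z)$. The intersection is transversal, because $\partial_\rho$ is transversal to the graph $\Psi_j^{-1}(L_j)$.

Along the segment from $0$ to $z$ we get
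\[
\int_0^z\chi_j\omega_j=\kappa_j\int_0^z\mathbf 1_j(X_j,\rho)\,dX_j=\kappa_jN_j(X_j(z,\rho),\rho).
\]
So integration of \eqref{lin} along this segment gives \eqref{main}. For $z=\gamma\in\Gamma$ this equation becomes
\[
2\kappa_j\,\alpha_j(\gamma)=\sS(M_{j-1}\kappa_{j-1})\,\alpha_{j-1}(\gamma)+\sS(M_{j+1}\kappa_{j+1})\,\alpha_{j+1}(\gamma).
\]
The forms $\alpha_{j-1}$ and $\alpha_{j+1}$ are independent, as $n\geq3$. Comparing with \eqref{alpha}, we find
\[
\kappa_j=\cos\tfrac\pi n\cdot\sS(M_{j-1}\kappa_{j-1})=\cos\tfrac\pi n\cdot\sS(M_{j+1}\kappa_{j+1}).
\]
This gives \eqref{kappa} and $\kappa_{j-1}=\kappa_{j+1}$. Since $\sS$ is injective on $L^2$, it also gives $M_{j-1}=M_{j+1}$. So the system is balanced. By the uniqueness in Lemma \ref{solv}, our $\kappa_j$ and $X_j$ are those of \S\ref{defs}. Hence the system is regular and produces the functions $\rho_j(z)$. Theorem \ref{th1} is proved. \qed

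\section{Proof of Theorem 1.2 and of Proposition 1.1}

Take a regular balanced system and put $y_j=\kappa_jX_j$. By Lemma \ref{solv} and equation \eqref{main}, $X_j$ is continuous in $(z,\rho)$. The intersection point with $L_j$ is unique, so $\rho_j(z)$ is continuous. It is $\Gamma$-periodic by \eqref{period}. Let $\chi_j$, $\tau_j$, $\omega_j$ and $\theta(\zeta)$ be the objects attached to the star $\brho(z)$.

\subsection{Smoothness}
Fix $z$ and a vector $e$. The difference quotient $q^t=(y(z+te)-y(z))/t$ solves
\[
q^t=\sK(\chi^tq^t),\qquad q^t_j-\alpha_j(e)\rho^a\in L^2 .
\]
Here $\chi^t_j(\rho)\in[0,1]$ is the mean value of $\mathbf 1_j(\cdot,\rho)$ between $X_j(z,\rho)$ and $X_j(z+te,\rho)$. As $t\to0$, it tends to $\chi_j(\rho)$ for every $\rho\neq\rho_j(z)$. By Lemma \ref{linear}, the solution for the cutoff $\chi$ is $\omega(e)$. The estimate in Lemma \ref{solv}(a) and dominated convergence give $q^t-\omega(e)\to0$ in $\calv$. Hence
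\begin{equation}\label{diff}
dv_j=\chi_j\omega_j,\qquad \kappa_j\,dX_j=\omega_j .
\end{equation}
The first identity holds in $L^2$ on bounded intervals of $\rho$. The second follows from it for every $\rho$ on applying $\sK$.

If $\brho$ is of class $C^k$, then \eqref{diff} shows that $X_j$ is of class $C^{k+1}$ in $(z,\rho)$. By transversality and the implicit function theorem, $\brho$ is then of class $C^{k+1}$. So $\brho$ is smooth, and by Lemma \ref{star} so are $g$ and $F$.

\subsection{The function $F$ is an integral}
By \eqref{lin} and \eqref{diff}, $\tau_j(u)=d(\sA v_j)(u)$ is closed for almost every $u$. By continuity it is closed for every $u$. For a real smooth function $\phi$ on $T$ put
\[
h(\zeta)=\int_Td\phi\wedge\theta(\zeta),\qquad 0<\arg\zeta<\pi/n .
\]
This function is holomorphic in the sector and continuous up to its boundary. It is real on the boundary, because $\tau_0$ and $\tau_1$ are closed. It tends to zero at infinity, because $\theta(\zeta)=\zeta\,dz+O(1/\zeta)$. By the maximum principle, $h=0$. So $\theta(\zeta)$ is closed, and \eqref{princ} holds on an open subset of each fibre. Therefore it holds identically.

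\subsection{The degree, and uniqueness}
By \eqref{period}, the point $(X_j(z,\rho_j(z)),\rho_j(z))$ runs over the whole of $L_j$. So $\rho_j$ is not constant. Choose $u$ in its range such that $(-1)^ju$ is generic and $u$ is a regular value of the height on $L_j$. A component of $\{\rho_j=u\}$ is then the projection of a fold, with some class $\gamma\neq0$. Along a lift of this component to $\cc$, the function $X_j(z,u)$ takes values in a discrete set, so it is constant. Hence $\alpha_j(\gamma)=0$. This gives $n$ different mirrors, and by Proposition \ref{normal} the degree of $g$ is $n$.

Finally, the pair $(g,F)$ determines $\brho(z)$ and the forms $\omega_j$. By \eqref{diff}, \eqref{period} and $X_j(0,\rho)=0$, these determine $\kappa_j$ and $X_j$, and hence the curves $L_j$. Theorem \ref{th2} is proved. \qed

\subsection{Profiles of small slope}
Consider a balanced system of graphs with $1\leq r_j\leq R$. The iteration in Lemma \ref{solv}(b) is monotone in the functions $M_j$. So $\kappa_j$ is bounded below by the solution for which all $M_j$ equal the indicator function of $(R,\infty)$. The contraction estimates bound $\|\kappa_j-\rho^a\|$ and, for $z$ in a fundamental domain, $\|v_j-\alpha_j(z)\rho^a\|$. Differentiating \eqref{kappa} and \eqref{main} in $\rho$, we get $|\partial_\rho X_j|\leq C(n,\Gamma,R)$ on $[1,R]$. By \eqref{period} this holds for all $z$.

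If $|r_j'|<1/C$, then $\rho-r_j(X_j(z,\rho))$ has positive derivative on $[1,R]$. It is negative for $\rho<1$ and positive for $\rho>R$. So it has exactly one zero, and this zero is simple. Proposition \ref{slope} is proved. \qed

\section{Conclusion}

Together with the known cases of degree $1$ and $2$, Theorems \ref{th1} and \ref{th2} describe all smooth metrics on the torus with a nontrivial polynomial integral. The description is constructive. One chooses balanced profiles, solves \eqref{kappa} and \eqref{main} by geometrically convergent iterations, checks transversality, and reads off the metric and the integral from a star.

Among closed orientable surfaces only the sphere remains, and our method does not settle this case. On the sphere the leading coefficient of the integral has zeros, and the complex roots of $F=t$ branch. So Lemma \ref{family}, on which the description rests, has no direct analogue there.

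\end{document}
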